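\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{property}[theorem]{Property}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathcal H^1}
\newcommand{\MM}{\mathcal M}
\newcommand{\AC}{\mathcal A}
\newcommand{\EE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\tG}{\tilde\Gamma}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}
\title[Circular maximal functions under a lower curvature bound]{The Bourgain and Wolff Circular Maximal Theorems on Surfaces with Curvature Bounded Below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bourgain's $L^p$ theorem and Wolff's $L^3$ theorem for circular maximal functions are known for small geodesic circles on a smooth surface. We prove both for the distance circles of every complete surface whose curvature is bounded below, with constants that depend on the surface only through this bound. The circles may cross the cut locus and need not be smooth or connected. In particular, both theorems hold uniformly on the boundaries of all convex bodies in $\RR^3$. They hold for $C^{1,1}$ metrics, and they can fail for $C^{1,a}$ metrics for each $a<1$. Toponogov's theorem takes the place of the cinematic curvature condition, and the topology of shortest paths takes the place of Fourier analysis and of cell decompositions.
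\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
Let $M$ be a surface with distance function $d$. Write $S(x,r)=\{y\colon d(x,y)=r\}$, and let $\HH$ denote length. We study the maximal functions
\begin{align*}
\MM f(x)&=\sup_{0<r\le1}\frac1r\int_{S(x,r)}|f|\,d\HH,\\
W^\delta f(r)&=\sup_{x\in M}\frac1\delta\int_{\{y\colon|d(x,y)-r|<\delta\}}|f|.
\end{align*}
For $M=\RR^2$, Bourgain \cite{Bourgain} proved that $\MM$ is bounded on $L^p$ for $p>2$. Wolff \cite{Wolff97} proved that $W^\delta\colon L^3(\RR^2)\to L^3([1/2,1])$ has norm $O_\epsilon(\delta^{-\epsilon})$. Both exponents are sharp.

The variable coefficient theory rests on Sogge's cinematic curvature condition \cite{Sogge}. Bourgain's theorem was extended to smooth families of curves with this property in \cite{Sogge,MSS}. For Wolff's theorem, Kolasa and Wolff \cite{KW} obtained a partial range of exponents. Zahl reached $L^3$ for algebraic families in \cite{Zahl1}, where he singled out the circles of a Riemannian metric as the next case, and then for smooth families in \cite{Zahl2}. Pramanik, Yang and Zahl \cite{PYZ} lowered the regularity to $C^2$ curves, or $C^3$ defining functions. Sharp local smoothing is now known on smooth compact surfaces \cite{GWZ,GLMX}.

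When applied to a metric, these results concern circles on which the distance function is smooth. Their constants depend on the injectivity radius and on derivatives of the metric. For rough coefficients, the closest results that we know are the off-diagonal local smoothing estimates of Rozendaal and Schippa \cite{RS} for $C^{1,1}$ coefficients, and a spherical maximal theorem of Lee and Rose \cite{LR} for operators with separated coefficients of bounded variation.

\subsection{New Results}
We show that a lower bound for the Gauss curvature $K$ is the only hypothesis needed. Surfaces are always connected and without boundary.

\begin{theorem}\label{thmB}
Let $M$ be a complete Riemannian surface with $K\ge-\kappa$, where $\kappa\geq0$. Then for every $p>2$ and every Borel function $f$,
\[
\norm{\MM f}_{L^p(M)}\le C_{p,\kappa}\norm f_{L^p(M)}.
\]
If $K\ge0$, then the supremum defining $\MM$ may be taken over all $r>0$, and the constant depends only on $p$.
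\end{theorem}

\begin{theorem}\label{thmW}
Let $M$ be a complete Riemannian surface with $K\ge-\kappa$. Then for $0<\delta\le1/4$,
\[
\|W^\delta f\|_{L^3([1/2,1])}\le C_\kappa(\log1/\delta)^4\norm f_{L^3(M)}.
\]
\end{theorem}

The uniformity of the constants lets us pass to singular surfaces.

\begin{theorem}\label{thmA}
Theorems \ref{thmB} and \ref{thmW} hold on every compact Alexandrov surface with curvature at least $-\kappa$. In particular, they hold with $\kappa=0$ for the intrinsic metric on the boundary of every convex body in $\RR^3$. They also hold for every $C^{1,1}$ metric on a closed surface.
\end{theorem}

\begin{corollary}\label{packing}
Let $M$ be any of these surfaces, and let $E\subset M$ be a Borel set. Consider the circles that meet $E$ in a set of positive length. If their centers form a set of positive area, then $E$ has positive area. If their radii form a set of positive measure, then $E$ has Hausdorff dimension $2$.
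\end{corollary}

The curvature hypothesis cannot be dropped, even for nearly $C^2$ metrics.

\begin{proposition}\label{sharp}
Let $M$ be either
\begin{itemize}
\item[(i)] a piecewise flat surface with a cone angle larger than $2\pi$, or
\item[(ii)] $\RR^2$ with the $C^{1,a}$ metric $du^2+(1+|u|^{1+a})^2dv^2$, where $0<a<1$.
\end{itemize}
Then $\MM$ is unbounded on $L^p$ for every $p<\infty$, and both conclusions of Corollary \ref{packing} fail.
\end{proposition}

Thus Bourgain's theorem holds on a closed piecewise flat surface if and only if all cone angles are at most $2\pi$. In (ii) the curvature lies in $L^q_{\rm loc}$ for $q<1/(1-a)$, so no finite integrability exponent can replace the lower bound.

\begin{remark}
A convex surface may have a dense set of conical points and dense cut loci. Its circles then have corners, and their number of components is not bounded. This is one reason to divide by $r$ and not by $\HH(S(x,r))$. The latter normalization fails whenever a single point is the farthest point from an open set of centers, as happens at a sharp tip.
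\end{remark}

\subsection{Proof Sketch}
Cinematic curvature gives two kinds of information. It bounds from below the angle at which two circles cross, and it bounds the number of solutions of certain systems of equations. Toponogov's theorem supplies the first kind. For the second, we join the solutions to the centers by shortest paths. The triangle inequality forces the resulting graph to be embedded, so Euler's formula and the Gauss--Bonnet theorem apply. This gives a bound for the intersections of two circles, and a version of Marstrand's three circle lemma \cite{Marstrand}.

For Theorem \ref{thmB} we count pairs and triples of circles tangent to a given one. This strategy is due to Marstrand \cite{Marstrand} and Schlag \cite{Schlag98}; see also \cite{HJ} for a geometric approach in $\RR^n$. The count of pairs bounds an energy in terms of its own square root. The count of triples shows that very close tangencies can be discarded. A stopping time argument replaces Littlewood--Paley theory when we sum over the scales of the radius.

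For Theorem \ref{thmW} we represent a tangency by the geodesic between the two centers. After random sampling, the resulting graph has no self-crossing four-cycle, and so has $O(m^{3/2})$ edges on $m$ vertices. That bound goes back to Pinchasi and Radoi\v ci\'c \cite{PR} and Marcus and Tardos \cite{MT}, and its sharp form is in \cite{JJMT}. Bipartite pairs and sampling are used in \cite{Wolff00}, an inductive bound on the multiplicity in \cite{Schlag03}, and the Marcus--Tardos theorem in \cite{PYZ}. In \cite{PYZ} that theorem is applied to lenses formed by the curves themselves, which we have no means to control here.

\section{Definitions and Initial Reductions}\label{secDef}
Until Section \ref{secSing}, $M$ is smooth and complete, with $K\ge-\kappa$. This hypothesis persists when all distances are multiplied by a factor at least $1$, and we call this \emph{rescaling}. Implicit constants depend only on $\kappa$, and on the parameter $\gamma$ when it is present. All lengths that we compare are $O(1)$.

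We write $d_x=d(x,\cdot)$, we write $|E|$ for area, and $[x,y]$ denotes a shortest path. We include $x$ in its own cut locus. This locus is closed and null, and off it $d_x$ is smooth and $[x,y]$ is unique. Given two centers $x,z$ and a point $y$ outside their cut loci, $\theta(y)\in[0,\pi]$ is the angle between $[y,x]$ and $[y,z]$. The Jacobian of $y\mapsto(d_x(y),d_z(y))$ is $\sin\theta(y)$. If $x\ne z$, it is nonzero almost everywhere.

A \emph{circle} is a pair $\Gamma=(x,r)$, which we also identify with the set $S(x,r)$. Put $\Gamma^\delta=\{|d_x-r|<\delta\}$. For $\Gamma=(x,r)$ and $\tG=(z,R)$, let
\[
d(\Gamma,\tG)=\max\{d(x,z),|R-r|\},\qquad
\Delta(\Gamma,\tG)=\big|d(x,z)-|R-r|\big|.
\]
The ball of radius $s$ about $\Gamma$ in $M\times\RR$ is $Q(\Gamma,s)=B(x,s)\times(r-s,r+s)$.

It is convenient to replace $\MM$ by $\AC=\sup_{k\le0}\AC_k$, where
\[
\AC_kf(x)=\sup_{2^k\le r<2^{k+1}}\ \sup_{0<\delta\le r/2}\frac1{r\delta}\int_{\{r-\delta<d_x<r\}}|f|.
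\]
Both $\AC$ and $W^\delta$ are bounded on $L^\infty$, by Property \ref{volume} below. We shall prove the following two estimates.

\begin{lemma}\label{weakB}
If $0<\gamma<1/12$, then $|\{\AC\chi_E>\alpha\}|\lesssim\alpha^{-2-12\gamma}|E|$ for all $E$ and $\alpha$.
\end{lemma}

\begin{lemma}\label{weakW}
Let $0<\delta\le1/2$ and $L=\log(1/\delta)$. Then for all $E$ and $\alpha$,
\[
|\{r\in[1,8]\colon W^\delta\chi_E(r)>\alpha\}|\lesssim L^8\alpha^{-3}|E|.
\]
\end{lemma}

In proving them we may assume that $M$ is oriented. Indeed, every point of an annulus about $x$ has a lift to the orientation cover at the same distance from a given lift of $x$.

\begin{proof}[Proof of Theorems \ref{thmB} and \ref{thmW}]
Lemma \ref{weakB} and Marcinkiewicz interpolation show that $\AC$ is bounded on $L^p$ for $p>2$. By \eqref{lengthArea} below, $\MM f\lesssim\AC f$ when $f\ge0$ is lower semicontinuous. Any $|f|$ has a lower semicontinuous majorant with almost the same $L^p$ norm. This proves the first part of Theorem \ref{thmB}. The second part follows because $K\ge0$ is invariant under all dilations.

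For Theorem \ref{thmW}, rescale by $2$ and let $\norm f_3=1$. The parts of $f$ where $|f|\le\delta$ or $|f|\ge1/\delta$ contribute $O(1)$ to $W^\delta f$. The rest splits into $O(L)$ dyadic level sets. Integrating Lemma \ref{weakW} over $\delta^2\le\alpha\lesssim1$ gives $\|W^\delta\chi_E\|_3\lesssim L^3|E|^{1/3}+\delta^2$. So each level set contributes $O(L^3)$.
\end{proof}

\section{Lower Curvature Bounds and their Implications}
We use three classical comparison theorems. For the first two, see \cite{Petersen}.

\begin{property}[Volume comparison]\label{volume}
Write the area element in polar coordinates about $x$ as $J(s,\omega)\,ds\,d\omega$, with $J=0$ beyond the cut distance. The Bishop--Gromov inequality gives
\begin{equation}\label{BG}
J(s,\omega)/s\lesssim J(s',\omega)/s'\lesssim1,\qquad0<s'\le s\lesssim1.
\end{equation}
Hence $|B(x,s)|\lesssim(s/s')^2|B(x,s')|\lesssim s^2$. In particular, area is doubling at bounded scales.

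Let $N_\delta F$ be the $\delta$-neighborhood of $F$. Sliding the points of a circle towards its center and using \eqref{BG}, we get
\begin{equation}\label{lengthArea}
\HH(S(x,r)\cap F)\lesssim\delta^{-1}\big|N_\delta F\cap\{r-\delta<d_x<r\}\big|,\qquad0<\delta\le r/2.
\end{equation}
So a circle meets a ball of radius $s$ in length $O(s)$. Finally, \eqref{BG} gives $\int J(s,\omega)\,d\omega\lesssim\rho^{-2}|B(x,\rho)|$ for $\rho\le s\lesssim1$, and therefore
\begin{equation}\label{annulusArea}
|\{|d_x-r|<3\rho\}|\lesssim\rho^{-1}|B(x,\rho)|,\qquad\rho\le1,\ r\lesssim1.
\end{equation}
\end{property}

\begin{property}[Angle comparison]
Suppose that two shortest paths of lengths $a,b\lesssim1$ leave a point at angle $\beta$, and that their other endpoints are at distance $\ell$. Then
\begin{align}
\ell^2-(a-b)^2&\lesssim ab\,\beta^2,\label{T1}\\
a+b-\ell&\gtrsim\min(a,b)\,(\pi-\beta)^2.\label{T2}
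\end{align}
By Toponogov's hinge theorem, it suffices to check these in constant curvature $-\kappa$. There they follow from the law of cosines.
\end{property}

\begin{property}[Bounded topology]\label{boundedTop}
Every ball of radius $100$ lies in an open set $D$ such that $\int_D|K|\lesssim1$, and such that $D$ is homeomorphic to a closed surface $\overline D$ of genus $O(1)$ with $O(1)$ points removed. In particular, $H_1(D;\ZZ_2)$ has $O(1)$ elements.

To see this, let $B_s$ be the concentric balls and let $\ell(s)$ be the length of $\partial B_s$. If $B_{103}=M$, take $D=M$ and use the Gauss--Bonnet theorem. Otherwise we use Fiala's inequality, in the form due to Hartman and Shiohama--Tanaka (see \cite[\S2.1]{BC}): for almost all $a<b$ below $102$,
\[
\ell(b)-\ell(a)\le\int_a^b\Big(2\pi\chi(B_s)-\int_{B_s}K\Big)\,ds.
\]
It is stated in \cite{BC} for noncompact surfaces, which we can arrange by changing $M$ outside $B_{102}$. Since $0\le\ell\lesssim1$, some $s\in(100,102)$ satisfies $\int_{B_s}K\le2\pi\chi(B_s)+C$. Also $\chi(B_s)\le2$, and the negative part of $K$ has integral $O(1)$ over $B_s$. So $D=B_s$ has the stated properties.
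\end{property}

\section{Topological Considerations}
We begin with the source of our embedded graphs.

\begin{lemma}\label{embed}
Let $U,V\subset M$ be finite, with $\#V\ge2$, and suppose that $d(u,v)=a(u)+b(v)$ on $U\times V$ for some functions $a,b$. Suppose that each $u\in U$ lies outside the cut loci of all $v\in V$, and that the paths $[u,v]$, $v\in V$, leave $u$ in distinct directions. Then the paths $[u,v]$ meet only at common endpoints.
\end{lemma}

\begin{proof}
By uniqueness of shortest paths, $[u,v]\cap[u,v']=\{u\}$ when $v\ne v'$.

Suppose that $w\in[u,v]\cap[u',v']$, where $u\ne u'$ and $v\ne v'$. The paths from $u$ to $v'$ and from $u'$ to $v$ through $w$ have total length
\[
d(u,v)+d(u',v')=d(u,v')+d(u',v).
\]
So both are shortest paths, and $w\in[u,v']\cap[u',v]$. This forces $w=u$ and $w=u'$, a contradiction.

Finally, suppose that $[u,v]$ and $[u',v]$ share a point other than $v$, where $u\ne u'$. Then one contains the other, say $u'\in[u,v]$. For $v'\ne v$ we get $d(u,u')=a(u)-a(u')=d(u,v')-d(u',v')$. So $u'\in[u,v']$ as well, which is again impossible.
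\end{proof}

Two circles may meet many times. However, few of their intersections have a small angle.

\begin{lemma}[Two circles]\label{two}
Let $x\ne z$ and $\ell=d(x,z)$. For almost every $(r,R)\in(0,50)^2$, at most $O(1)$ points $y\in S(x,r)\cap S(z,R)$ have $\theta(y)\le\pi/3$. At each of them,
\begin{equation}\label{angleLower}
\frac1{\sin\theta(y)}\lesssim\Big(\frac{rR}{\ell^2-(R-r)^2}\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Inequality \eqref{angleLower} is \eqref{T1}. For almost every $(r,R)$, the area formula shows that the map $P=(d_x-r,d_z-R)$ has only regular zeros, all outside the two cut loci. By compactness there are finitely many, say $k$, and we may assume $k\ge2$. By Lemma \ref{embed}, joining all the zeros to $x$ and $z$ embeds the graph $K_{2,k}$ in a domain $D$ as in Property \ref{boundedTop}.

The Euler characteristics of the faces in $\overline D$ add up to $\chi(\overline D)+k-2$. So at least $k-O(1)$ faces are disks. Every face has at least four corners, and there are $4k$ corners in total. Hence all but $O(1)$ corners belong to faces that are quadrilateral disks contained in $D$.

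Let $F$ be such a face, with vertices $x,y,z,y'$. We claim that if its angle at $y$ exceeds $\pi$, then so does its angle at $y'$. Cut off the corners $y$ and $y'$ by small arcs. The map $P$ has no zero on the remaining disk, so it has winding number zero on the boundary. Let us count the crossings of the ray $\{P_1=P_2>0\}$. There are none on the four sides, where one coordinate of $P$ is negative. At $y$, the differential of $P$ is invertible, and the preimage of the ray bisects the sector of angle $2\pi-\theta(y)$. So the small arc at $y$ crosses the ray once, transversally, if the angle of $F$ at $y$ exceeds $\pi$. Otherwise it misses the ray. The same holds at $y'$. The total number of crossings is even, which proves the claim.

A zero $y$ with $\theta(y)\le\pi/3$ has a corner of angle at least $5\pi/3$. If this corner lies in a face $F$ as above, then the Gauss--Bonnet theorem gives
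\[
\int_FK\ge\frac{5\pi}3+\pi-2\pi=\frac{2\pi}3.
\]
Since $\int_D|K|\lesssim1$, there are $O(1)$ such faces.
\end{proof}

\begin{corollary}\label{area}
Let $\Gamma_i=(z_i,R_i)$, $i=1,2$, have distinct centers. Let $\eps>0$ and $a<50$, and let $I\subset[0,a]$ be an interval. The set of $y$ with
\[
d_{z_1}(y)\in I,\quad d_{z_2}(y)\le a,\quad|d_{z_1}(y)-d_{z_2}(y)-(R_1-R_2)|\le6\eps,\quad\theta(y)\le\pi/3
\]
has area
\[
\lesssim\frac{a|I|\,\eps}{d(\Gamma_1,\Gamma_2)^{1/2}(\Delta(\Gamma_1,\Gamma_2)+\eps)^{1/2}}.
\]
\end{corollary}

\begin{proof}
Put $\ell=d(z_1,z_2)$. By Lemma \ref{two} and the area formula, the area is $\lesssim a|I|\int(\ell^2-u^2)^{-1/2}du$. The integral is over $|u|<\ell$ and $|u-(R_1-R_2)|\le6\eps$. It is at most $\pi$, which suffices if $d(\Gamma_1,\Gamma_2)\le24\eps$. Otherwise, either the range is empty or $\ell\sim d(\Gamma_1,\Gamma_2)$. In the latter case use $\ell^2-u^2\ge\ell(\ell-|u|)$ and $\int(\ell-|u|)^{-1/2}du\lesssim\eps(\Delta+\eps)^{-1/2}$.
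\end{proof}

The next two lemmas use the following fact about an oriented surface $D$.
\begin{itemize}
\item[$(*)$] Let $x$ and $x'$ be joined by three arcs that are otherwise disjoint. If the closed curves formed by these arcs vanish in $H_1(D;\ZZ_2)$, then the arcs have opposite cyclic orders at $x$ and $x'$.
\end{itemize}
Indeed, if the orders agree, then a regular neighborhood of the arcs is a punctured torus. In it, two of the closed curves have odd intersection number.

The first lemma is a version of the classical fact that three sites in the plane determine at most two Voronoi vertices.

\begin{lemma}[Three circles]\label{three}
Given $z_1,z_2,z_3\in M$ and $R_1,R_2,R_3\in\RR$, the system
\[
d(x,z_i)+r=R_i,\qquad i=1,2,3,
\]
has $O(1)$ solutions $(x,r)$ such that $x$ is within distance $50$ of each $z_i$, lies outside their cut loci, and sees them in three distinct directions.
\end{lemma}

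\begin{proof}
To each solution attach the cyclic order of the paths $[x,z_i]$ at $x$. Attach also the mod $2$ homology classes in $D$ of the paths $z_1xz_2$ and $z_1xz_3$, with fixed endpoints. These data take $O(1)$ values. By Lemma \ref{embed} and $(*)$, different solutions have different data.
\end{proof}

\begin{lemma}\label{fourCycles}
Let a bipartite graph with $m$ vertices be drawn in $M$, with shortest paths of length at most $1$ as edges. Suppose that adjacent edges meet only at their common vertex, and that opposite edges of every four-cycle are disjoint. Then the graph has $O(m^{3/2})$ edges.
\end{lemma}

\begin{proof}
We use the following theorem from \cite{JJMT}. Let $A^1,\dots,A^m$ be cyclic orders on subsets of a set of $m$ symbols. If the common elements of any two of them appear in opposite cyclic orders, then $\sum_i\#A^i=O(m^{3/2})$.

Using a cover by balls with bounded overlap, we may assume that the graph lies in one domain $D$. Join each vertex to a base point by a path in $D$. Each edge then determines a class in $H_1(D;\ZZ_2)$. Keep only the edges in the most popular class, which are a fixed proportion of all edges. Now every four-cycle is null-homologous. If two vertices have three common neighbors, then $(*)$ applies to the six edges involved. So the cyclically ordered lists of neighbors satisfy the hypothesis of the theorem.
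\end{proof}

\section{Counting tangencies for measures on the space of circles}
Fix $0<\gamma<1/12$ and put $q=2+12\gamma$. We write $\norm\nu$ for the mass of a measure $\nu$. The main step towards Lemma \ref{weakB} is an estimate for circles of radius about $1$.

\begin{lemma}\label{local}
Let $0<\rho\le1$. Let $\nu$ be an absolutely continuous measure carried by $Q(\Gamma_0,\rho)\cap\{1/2<r<2\}$, such that
\begin{equation}\label{growth}
\nu(Q(\Gamma,s))\le(\rho/s)^\gamma|B(x,s)|\qquad\text{for all }\Gamma=(x,r)\text{ and }0<s\le\rho.
\end{equation}
If $\HH(\Gamma\cap E)\ge\alpha$ for $\nu$-almost every $\Gamma$, then $|E|\gtrsim\alpha^q\norm\nu/\rho$.
\end{lemma}

\begin{proof}
We may assume $\alpha\lesssim1$. Put $\lambda=c\alpha^{12}$, with $c$ small. Below, $t\le4\rho$ and $\eps\le2t$ are dyadic numbers. By doubling, \eqref{growth} holds up to a constant for all $s\lesssim\rho$. For $\Gamma=(x,r)$ let
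\[
T_{t,\eps}(\Gamma)=\{(z,R)\colon d(x,z)\le t,\ |d(x,z)+r-R|\le\eps\}.
\]
Note that $T_{t,\eps}(\Gamma)\subset T_{3t,3\eps}(\Gamma')$ for all $\Gamma'\in Q(\Gamma,\eps)$.

Suppose that $F,F^*\geq0$ satisfy $F(\Gamma)\le F^*(\Gamma')$ for almost every $\Gamma'\in Q(\Gamma,\eps)$. Averaging over $\Gamma'$ and using doubling and \eqref{growth}, we find
\begin{equation}\label{average}
\int F\,d\nu\lesssim\frac{(\rho/\eps)^\gamma}\eps\int_{M\times\RR}F^*(x',r')\,dx'\,dr'.
\end{equation}

\smallskip\noindent\emph{Step 1: pairs.} Consider the energy
\[
\EE=\iint d(\Gamma,\tG)^{-1/2}\Big(\Delta(\Gamma,\tG)+\frac\lambda\rho\,d(\Gamma,\tG)^2\Big)^{-1/2}d\nu(\Gamma)\,d\nu(\tG).
\]
It is finite by \eqref{growth}. We claim that
\begin{equation}\label{energy}
\EE\lesssim\lambda^{-\gamma}\rho\norm\nu.
\end{equation}
Put $\eps_t=\lambda t^2/(4\rho)$ and $N(t,\eps)=\int\nu(T_{t,\eps}(\Gamma))\,d\nu(\Gamma)$. By symmetry and dyadic decomposition,
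\begin{equation}\label{dyadicEnergy}
\EE\lesssim\sum_t\sum_{\eps\ge\eps_t}(t\eps)^{-1/2}N(t,\eps).
\end{equation}

Fix $t$ and $\eps\ge\eps_t$. Divide the directions at $x'$ into six equal sectors. By Cauchy--Schwarz, $\nu(T_{3t,3\eps}(x',r'))^2$ is at most six times the measure of the pairs $\Gamma_1,\Gamma_2\in T_{3t,3\eps}(x',r')$ whose centers subtend an angle at most $\pi/3$ at $x'$.

Now fix such a pair and let $(x',r')$ vary. The point $x'$ is confined to a set as in Corollary \ref{area}, with $a=|I|=3t$. Given $x'$, the number $r'$ is confined to an interval of length $6\eps$. Also $d(\Gamma_1,\Gamma_2)\lesssim t$, so $\eps\gtrsim\lambda d(\Gamma_1,\Gamma_2)^2/\rho$. It follows that
\[
\int\nu\big(T_{3t,3\eps}(x',r')\big)^2dx'\,dr'\lesssim\eps^2t^2\EE.
\]
By Cauchy--Schwarz and \eqref{average}, $N(t,\eps)^2\lesssim\norm\nu(\rho/\eps)^\gamma\eps t^2\EE$. Inserting this into \eqref{dyadicEnergy} gives
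\[
\EE\lesssim\sum_t\big(\lambda^{-\gamma}(\rho/t)^{2\gamma}t\norm\nu\EE\big)^{1/2}\lesssim\big(\lambda^{-\gamma}\rho\norm\nu\EE\big)^{1/2}.
\]
This proves \eqref{energy}.

\smallskip\noindent\emph{Step 2: triples.} Now suppose that $\eps<2\lambda t^2/\rho$. Put $\phi=(\eps/t)^{1/12}$, which is small. Given $\Gamma=(x,r)$, let $\mathcal P_{t,\eps}(\Gamma)$ be the set of circles $\tG=(z,R)$ that meet $\Gamma$ and satisfy
\[
R\ge r,\qquad t/2<d(x,z)\le t,\qquad\eps/2<\Delta(\Gamma,\tG)\le\eps.
\]
If $y\in\Gamma\cap\tG$, then $d(z,x)+d(x,y)-d(z,y)=\Delta(\Gamma,\tG)$. By \eqref{T2}, the direction of $y$ at $x$ is within $O(\phi^6)$ of the direction opposite to $z$. By \eqref{T1}, the set $\Gamma\cap\tG$ therefore has diameter at most $\phi$.

Fix a finite $\phi$-net of a compact set that contains all our circles. Choose two points of the net so as to minimize
\[
b(\Gamma)=\nu\{\tG\in\mathcal P_{t,\eps}(\Gamma)\colon\Gamma\cap\tG\not\subset Y_{t,\eps}(\Gamma)\},
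\]
where $Y_{t,\eps}(\Gamma)$ is the union of the balls of radius $5\phi$ about these points. Consider the triples $\Gamma_i=(z_i,R_i)\in\mathcal P_{t,\eps}(\Gamma)$ for which the three sets $\Gamma\cap\Gamma_i$ are at mutual distances at least $\phi$. Choosing the $\Gamma_i$ one at a time, we see that these triples have $\nu^3$-measure at least $b(\Gamma)^3$.

Take such a triple, points $y_i\in\Gamma\cap\Gamma_i$, and $(x',r')\in Q(\Gamma,\eps)$. By \eqref{T1}, the directions of the $y_i$ at $x'$ are $\gtrsim\phi$ apart. We also have $d(z_i,x')+d(x',y_i)-d(z_i,y_i)\le3\eps$. So \eqref{T2} shows that the directions of the $z_i$ at $x'$ are $\gtrsim\phi$ apart as well. Hence \eqref{average} applies to $F=b^3$, where $F^*(x',r')$ is the measure of the triples in $T_{3t,3\eps}(x',r')$ with this separation.

Fix a triple and let $(x',r')$ vary. The Jacobian of the map $(x',r')\mapsto(d(x',z_i)+r')_{i=1}^3$ is twice the area of the triangle formed by the unit vectors $\nabla d_{z_i}(x')$. So it is $\gtrsim\phi^3$ at the points in question. By Lemma \ref{three} and the area formula, these points have measure $O(\eps^3\phi^{-3})$. The three circles are within $O(t)$ of each other, so \eqref{growth} gives
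\[
\int F^*\,dx'\,dr'\lesssim\eps^3\phi^{-3}\norm\nu\big((\rho/t)^\gamma t^2\big)^2.
\]
By \eqref{average} and H\"older's inequality, $\int b\,d\nu\lesssim(\rho/\eps)^\gamma\eps^{2/3}t^{4/3}\phi^{-1}\norm\nu$. Thus
\begin{equation}\label{triples}
(t\eps)^{-1/2}\int b\,d\nu\lesssim t\,(\rho/t)^\gamma(\eps/t)^{1/12-\gamma}\norm\nu.
\end{equation}
The right side sums over $t$ and $\eps$ to $O(\rho\norm\nu)$.

\smallskip\noindent\emph{Step 3: conclusion.} Let $Y(\Gamma)$ be the union of the sets $Y_{t,\eps}(\Gamma)$ from Step 2. By \eqref{lengthArea},
\[
\HH(\Gamma\cap Y(\Gamma))\lesssim\sum_t\sum_{\eps<2\lambda t^2/\rho}(\eps/t)^{1/12}\lesssim\lambda^{1/12}.
\]
This is at most $\alpha/2$ if $c$ is small. Write $\nu(x,r)$ for the density of $\nu$, and put
\[
\mu(y)=\int_M\nu(x,d_x(y))\,\chi_{\{y\notin Y(x,d_x(y))\}}\,dx.
\]
The coarea formula gives $\int_E\mu\ge\alpha\norm\nu/2$.

To estimate $\int\mu^2$, use six sectors at $y$ to keep only the pairs of centers with $\theta(y)\le\pi/3$. By symmetry, keep only the pairs with $r\le R$. The area formula and Lemma \ref{two} then give
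\[
\int\mu^2\lesssim\iint_{r\le R,\ \Gamma\cap\tG\not\subset Y(\Gamma)}\big(d(\Gamma,\tG)\Delta(\Gamma,\tG)\big)^{-1/2}d\nu(\Gamma)\,d\nu(\tG).
\]
The pairs with $\Delta\ge\lambda d^2/\rho$ contribute $O(\EE)$. The remaining pairs are controlled by \eqref{triples}. Hence $\int\mu^2\lesssim\alpha^{-12\gamma}\rho\norm\nu$, and the lemma follows from $(\int_E\mu)^2\le|E|\int\mu^2$.
\end{proof}

The slack in \eqref{growth} yields the two facts needed to sum over scales.

\begin{lemma}\label{scales}
Let $B$ be a unit ball, let $X\subset B\cap\{\AC_0\chi_E>\alpha\}$, and suppose that $\xi=|X|/|B|>0$. Then:
\begin{itemize}
\item[(i)] $|X|\lesssim\alpha^{-q}\xi^{\gamma/2}|E|$;
\item[(ii)] there is a ball $B'$ of radius $\rho$, with $\xi^{1/\gamma}\lesssim\rho\le1$, such that $|E\cap B'|\gtrsim\alpha^q|B'|$.
\end{itemize}
\end{lemma}

\begin{proof}
For each $x\in X$, the radii $r\in(1/2,2)$ with $\HH(S(x,r)\cap E)\ge\alpha/2$ form a set of positive measure. Put normalized Lebesgue measure on this set and integrate over $X$. This defines an absolutely continuous measure $\nu_X$ whose projection to $M$ is $\chi_X\,dx$.

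For $s\le1$, Property \ref{volume} gives
\[
\nu_X(Q(\Gamma,s))\lesssim\min(1,\xi s^{-2})\,|B(x,s)|\le\xi^{\gamma/2}s^{-\gamma}|B(x,s)|.
\]
So (i) is Lemma \ref{local} with $\rho=1$ and $\nu=c\xi^{-\gamma/2}\nu_X$.

For (ii), consider the quantity $s^\gamma\nu_X(Q(\Gamma,s))/|B(x,s)|$ for $s\le1$. It is at most $s^\gamma$, and its supremum is at least $\xi$. Choose $Q=Q((x_0,r_0),\rho)$ attaining at least half of the supremum. Then $\rho^\gamma\ge\xi/2$. The restriction of $\nu_X$ to $Q$, normalized to have mass $|B(x_0,\rho)|/2$, satisfies \eqref{growth}. Its circles lie in $A=\{|d_{x_0}-r_0|<2\rho\}$. Lemma \ref{local} therefore gives
\[
|E\cap A|\gtrsim\alpha^q\rho^{-1}|B(x_0,\rho)|.
\]
By doubling and \eqref{annulusArea}, $A$ is covered by balls of radius $\rho$ with total area $O(\rho^{-1}|B(x_0,\rho)|)$. One of them is the required ball.
\end{proof}

\begin{proof}[Proof of Lemma \ref{weakB}]
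We may assume $\alpha\lesssim1$. Put $\eta=c_1\alpha^q$, with $c_1$ small. For $y\in E$, let $s(y)$ be the supremum of the radii, at most $1$, of the balls that contain $y$ and in which $E$ has density greater than $\eta$. Then $s(y)>0$ for almost every $y\in E$.

Let $X_0$ be the set of $x$ such that $E$ has density greater than $c_2\eta$ in some ball $B(x,s)$ with $s\le4$. The Hardy--Littlewood theorem gives $|X_0|\lesssim\alpha^{-q}|E|$. If $c_2$ is small, then doubling shows that
\begin{equation}\label{stopping}
s(y)\le2^k\qquad\text{whenever }x\notin X_0,\ k\le0,\ y\in E\cap B(x,2^{k+1}).
\end{equation}

Fix $k\le0$ and a ball $B$ of radius $2^k$. Let $X_B=(B\cap\{\AC_k\chi_E>\alpha\})\setminus X_0$, and suppose that $\xi=|X_B|/|B|>0$. With $c_3$ small, put
\[
F=\{y\in E\colon s(y)<c_3\xi^{1/\gamma}2^k\}.
\]
The set $F$ has density at most $\eta$ in every ball of radius between $c_3\xi^{1/\gamma}2^k$ and $2^k$. After rescaling by $2^{-k}$, Lemma \ref{scales}(ii) shows that $\AC_k\chi_F>\alpha/2$ on less than half of $X_B$. On the rest of $X_B$, \eqref{stopping} gives $\AC_k\chi_{E_B}>\alpha/2$, where
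\[
E_B=\{y\in E\cap3B\colon c_3\xi^{1/\gamma}2^k\le s(y)\le2^k\}.
\]
By Lemma \ref{scales}(i),
\[
|X_B|\lesssim\alpha^{-q}\xi^{\gamma/2}|E_B|\lesssim\alpha^{-q}\int_{E\cap3B\cap\{s\le2^k\}}\big(2^{-k}s(y)\big)^{\gamma^2/2}dy.
\]
Sum this over a cover of $M$ by balls $B$ whose triples have bounded overlap. Then sum the geometric series in $k$. We obtain $|\{\AC\chi_E>\alpha\}\setminus X_0|\lesssim\alpha^{-q}|E|$.
\end{proof}

\section{Counting tangencies between bipartite families of circles}
We now prove Lemma \ref{weakW}. Let $\Lambda=\Lambda(\delta)$ be the least number at least $1$ such that
\begin{equation}\label{LambdaDef}
|\{r\in[1,8]\colon W^h\chi_E(r)>\alpha\}|\le\Lambda\alpha^{-3}|E|
\end{equation}
for all oriented surfaces with $K\ge-\kappa$, all $h\in[\delta,1/2]$, and all $E$ and $\alpha$. It is finite, since $W^h\chi_E\lesssim\min(1,|E|/\delta)$. We shall show that $\Lambda\lesssim L^4\Lambda^{1/2}$. First we record a dual form of \eqref{LambdaDef}.

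\begin{lemma}\label{dual}
Let $\delta\le h\le t/4$ and $t\le1$. Consider $n$ circles with $\delta$-separated radii in $[t,5t]$. Let $H$ be the set of points that lie in more than $P$ of the annuli $\Gamma^h$. Then
\[
\sum_\Gamma|H\cap\Gamma^h|\lesssim\Big(\frac{\Lambda h}{P\delta}\Big)^{1/2}nht.
\]
\end{lemma}

\begin{proof}
Rescale by $1/t$, and put $h'=h/t$ and $\delta'=\delta/t$. Let $\Sigma$ be the rescaled sum. If $\Gamma$ has rescaled radius $r$, then $W^{2h'}\chi_H\ge|H\cap\Gamma^{h'}|/(2h')$ on $[r,r+\delta')$. Integrate over these disjoint intervals and use \eqref{LambdaDef}. This gives
\[
\Sigma\lesssim(h'/\delta')(\Lambda|H|)^{1/3}(n\delta')^{2/3}.
\]
Since $|H|\le\Sigma/P$, we get $\Sigma\lesssim(\Lambda h'/P\delta')^{1/2}nh'$. Finally, multiply by $t^2$.
\end{proof}

Let $I$ and $I'$ be dyadic intervals of length $t\le1/8$ that meet $[1,8]$. Suppose that $I'$ lies to the right of $I$, at distance $t$ or $2t$. Let $\eps\in[\delta,c_0t]$ be dyadic, where $c_0$ is a small constant. We call $(I,I',\eps)$ a \emph{class}. A \emph{tangency} of this class is a pair $\Gamma=(x,r)$, $\tG=(z,R)$ with
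\[
r\in I,\qquad R\in I',\qquad\Delta(\Gamma,\tG)\le\eps,\qquad\Gamma^\delta\cap\tG^\delta\ne\emptyset.
\]
Put $t_1=\inf I-t$. For a circle $\Gamma=(x,r)$ with $r\in I\cup I'$, define the \emph{shrunken circle} $\Gamma_*=(x,r-t_1)$. Its radius lies in $[t,5t]$. If $r\in I$ and $y\in\Gamma^\delta$, let $y_*$ be the point of $[x,y]$ on $\Gamma_*$. The next lemma is the reason for shrinking the circles.

\begin{lemma}\label{crossing}
There is a constant $C_1$ such that the following holds for all sufficiently small $c_0$. Let $\Gamma=(x,r)$, $\Gamma'=(x',r')$, $\tG=(z,R)$ and $\tG'=(z',R')$. Suppose that $(\Gamma,\tG)$, $(\Gamma,\tG')$, $(\Gamma',\tG)$ and $(\Gamma',\tG')$ are tangencies of one class, and that $[x,z]$ meets $[x',z']$. Then for every $y\in\Gamma^\delta\cap\tG^\delta$,
\[
y_*\in(\Gamma'_*)^{C_1\eps}\cup(\tG'_*)^{C_1\eps}.
\]
\end{lemma}

\begin{proof}
Write $a\approx b$ for $|a-b|\lesssim\eps$. Call a chain of points \emph{straight} if the sum of its consecutive distances is $\approx$ the distance between its ends. Subchains of a straight chain are straight. We use the following consequence of angle comparison.
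\begin{itemize}
\item[$(**)$] Let $(u,v,w_1)$ and $(u,v,w_2)$ be straight. Suppose that $d(u,v)$, $d(v,w_1)$, $d(v,w_2)$ and $|d(v,w_1)-d(v,w_2)|$ are all $\sim t$. Then $d(w_1,w_2)\approx|d(v,w_1)-d(v,w_2)|$.
\end{itemize}
Indeed, \eqref{T2} shows that $[v,w_1]$ and $[v,w_2]$ make an angle $O(\sqrt{\eps/t})$, and then \eqref{T1} applies.

Let $w\in[x,z]\cap[x',z']$. The tangencies give $d(x,z)+d(x',z')\approx d(x,z')+d(x',z)$. Hence $(z,w,x')$ and $(z',w,x)$ are both straight. The chain $(z,w,x,y_*,y)$ is straight as well.

Suppose first that $d(z,w)\ge t/2$. Let $v$ be the point of $[z,w]\subset[z,x]$ at distance $t/2$ from $z$. Then $(z,v,x')$ and $(z,v,y_*)$ are straight, and
\[
d(v,x')\approx R-r'-t/2,\qquad d(v,y_*)\approx R-t_1-t/2.
\]
By $(**)$, $d(x',y_*)\approx r'-t_1$. So $y_*$ lies in $(\Gamma'_*)^{C_1\eps}$.

Suppose next that $d(z,w)<t/2$. Then $d(w,x)\ge t/4$. Choose $y'\in\Gamma^\delta\cap(\tG')^\delta$. Let $y^+$ be the point of $[x,y']$ at distance $2(r-t_1)$ from $x$; it exists because $2(r-t_1)\le4t\le r-\delta$. The chain $(z',w,x,y^+,y')$ is straight. Applying $(**)$ to $(w,x,y_*)$ and $(w,x,y^+)$, we get $d(y_*,y^+)\approx r-t_1$. Since $d(z',y^+)\approx R'-r+2(r-t_1)$, it follows that
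\[
d(z',y_*)\ge R'-t_1-O(\eps).
\]
On the other hand, $d(z',y_*)\le d(z',x)+d(x,y_*)\approx R'-t_1$. So $y_*$ lies in $(\tG'_*)^{C_1\eps}$.
\end{proof}

We may take $C_1\ge1$, and we now fix $c_0\le1/(8C_1)$.

\begin{proof}[Proof of Lemma \ref{weakW}]
We may assume $\alpha\lesssim1$. Choose $N$ circles with $\delta$-separated radii in a subinterval of $[1,8]$ of length $1/8$, such that
\[
|E\cap\Gamma^\delta|>\alpha\delta\quad\text{for each }\Gamma,\qquad|\{r\in[1,8]\colon W^\delta\chi_E(r)>\alpha\}|\lesssim\delta N.
\]
After a small perturbation, the centers are distinct, and none of them lies on a shortest path between two others. Two shortest paths that join a center to different centers then meet only at their common endpoint. Each circle has its radius in $I\cup I'$ for $O(L^2)$ classes.

\smallskip\noindent\emph{Removing crowded points.} Fix a class, and let $n\lesssim t/\delta$ be the number of our circles with radius in $I\cup I'$. Put $h=C_1\eps$ and
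\[
P=C_2\Lambda L^4\alpha^{-2}\eps/\delta,
\]
where $C_2$ is large. In particular $P\ge1$. Let $\Gamma=(x,r)$ with $r\in I$, and let $y\in\Gamma^\delta$ lie off the cut locus of $x$. Call $(\Gamma,y)$ \emph{crowded} if $y_*$ lies in the annuli of width parameter $h$ about more than $P$ of the $n$ shrunken circles.

Let $H$ be the set from Lemma \ref{dual} for the shrunken circles, with $2h$ in place of $h$. If $(\Gamma,y)$ is crowded, then the segment of $[x,y]$ of length $h$ that ends at $y_*$ lies in $H\cap\Gamma_*^{2h}$. By \eqref{BG}, the crowded points of $\Gamma^\delta$ therefore have area $\lesssim\delta(ht)^{-1}|H\cap\Gamma_*^{2h}|$. By Lemma \ref{dual}, these areas sum over $\Gamma$ to
\[
\lesssim\delta n\Big(\frac{\Lambda h}{P\delta}\Big)^{1/2}\lesssim C_2^{-1/2}L^{-2}\alpha\delta n.
\]
Let $G(\Gamma)$ be $\Gamma^\delta$ with the cut locus of $x$, and the points that are crowded for some class, removed. Put $\mu=\sum_\Gamma\chi_{G(\Gamma)}$. If $C_2$ is large, then
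\begin{equation}\label{muLower}
\int_E\mu\ge\alpha\delta N/2.
\end{equation}

\smallskip\noindent\emph{Counting the remaining tangencies.} Call a tangency $(\Gamma,\tG)$ of the class \emph{good} if $G(\Gamma)$ meets $\tG^\delta$. For each good tangency, fix a point $y$ in this intersection. We claim that the number of good tangencies is $O(P^{1/2}n^{3/2})$.

Select each of the $n$ circles independently with probability $1/(2P)$, and let $m$ be the number selected. Keep a good tangency if both of its circles are selected, and no other selected circle $\Gamma'$ has $y_*\in(\Gamma'_*)^h$. Since $(\Gamma,y)$ is not crowded, each good tangency is kept with probability at least $1/(8P^2)$.

Draw each kept tangency as a shortest path between the two centers. By Lemma \ref{crossing}, opposite edges of a four-cycle are disjoint. By Lemma \ref{fourCycles}, the number of kept tangencies is $O((m(m-1))^{3/4})$. By Jensen's inequality, its expectation is $O((n/P)^{3/2})$. This proves the claim. Using $n\lesssim t/\delta$, we conclude that
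\begin{equation}\label{goodCount}
\#\{\text{good tangencies}\}\lesssim\Lambda^{1/2}L^2\alpha^{-1}(t\eps)^{1/2}n/\delta.
\end{equation}

\smallskip\noindent\emph{Conclusion.} Using six sectors at each point, and then Corollary \ref{area}, we have
\[
\int\mu^2\lesssim\delta N+\sum_{\substack{r<R\\G(\Gamma)\cap\tG^\delta\ne\emptyset}}\frac{\delta^2}{d(\Gamma,\tG)^{1/2}(\Delta(\Gamma,\tG)+\delta)^{1/2}}.
\]
A pair with $\Delta+\delta>c_0(R-r)/8$ contributes $O(\delta^2/(R-r))$. Since the radii are $\delta$-separated, such pairs contribute $O(L\delta N)$ in total.

For any other pair, choose dyadic intervals $I\ni r$ and $I'\ni R$ of equal length $t$, at distance $t$ or $2t$. Then $t\le R-r\le4t$. Let $\eps$ be the least dyadic number that is at least $\Delta+\delta$. The pair is a good tangency of the class $(I,I',\eps)$, and it contributes $O(\delta^2(t\eps)^{-1/2})$. Summing \eqref{goodCount} over the classes gives
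\[
\int\mu^2\lesssim\Lambda^{1/2}L^4\alpha^{-1}\delta N.
\]
Together with \eqref{muLower} and Cauchy--Schwarz, this yields $\delta N\lesssim\Lambda^{1/2}L^4\alpha^{-3}|E|$.

The same argument applies with any $h\in[\delta,1/2]$ in place of $\delta$, and $\Lambda(h)\le\Lambda(\delta)$. Hence $\Lambda\lesssim L^4\Lambda^{1/2}$, that is, $\Lambda\lesssim L^8$.
\end{proof}

\section{Singular surfaces and other generalizations}\label{secSing}

\begin{proof}[Proof of Theorem \ref{thmA}]
A compact Alexandrov surface $M$ with curvature at least $-\kappa$ is a Gromov--Hausdorff limit of closed Riemannian surfaces $M_i$ with $K\ge-\kappa$; see \cite[\S2]{IRV}. The area measures converge weakly \cite[Theorem 10.8]{BGP}. Realize this convergence inside one compact metric space, and let $f\ge0$ be continuous on that space.

The annuli that define $\AC$ and $W^\delta$ are open. So if $x_i\in M_i$ and $x_i\to x\in M$, then
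\[
\AC_Mf(x)\le\liminf_i\AC_{M_i}f(x_i),\qquad W_M^\delta f(r)\le\liminf_iW_{M_i}^\delta f(r).
\]
By Fatou's lemma, in its form for weakly convergent measures, the $L^p$ bounds for $\AC$ and $W^\delta$ pass to $M$. Monotone convergence extends them to lower semicontinuous $f$, and majorization extends them to all $f$.

Inequality \eqref{lengthArea} also holds on $M$. Indeed, by comparison, sliding points of $S(x,r)$ along shortest paths to $S(x,s)$, with $r/2\le s\le r$, reduces distances by at most a bounded factor. The coarea inequality then gives \eqref{lengthArea}. So $\MM$ is controlled as in Section \ref{secDef}.

Convex surfaces are Alexandrov surfaces of nonnegative curvature. A $C^{1,1}$ metric on a closed surface is a uniform limit of its mollifications. These have uniformly bounded curvature, so the metric is an Alexandrov metric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{packing}]
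We may dilate $M$, at the cost of changing $\kappa$. The first statement then follows by applying Theorem \ref{thmB} to $\chi_E$.

For the second, we may assume that there are $c>0$ and a set $\mathcal R\subset[1/2,1]$ of positive outer measure, such that for each $r\in\mathcal R$ some circle of radius $r$ meets $E$ in length at least $c$. Suppose that $\dim E<s<2$. Cover $E$ by balls of radii $2^{-j}$, with $j\ge j_0$, using at most $2^{js}$ balls of each radius. Let $E_j$ be the union of the doubles of the balls of radius $2^{-j}$. For each $r\in\mathcal R$, pigeonholing and \eqref{lengthArea} give a $j$ with $W^{2^{-j}}\chi_{E_j}(r)\gtrsim cj^{-2}$. By Theorem \ref{thmW},
\[
|\mathcal R|\lesssim c^{-3}\sum_{j\ge j_0}j^{18}2^{-j(2-s)}.
\]
This tends to $0$ as $j_0\to\infty$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
In each case we find a point $o$, and nonempty open sets $U,V$ close to $o$, such that
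\begin{equation}\label{branch}
d(x,y)=d(x,o)+d(o,y),\qquad x\in U,\ y\in V.
\end{equation}
Given these, choose $s$ so that $E=V\cap S(o,s)$ has positive and finite length. Every circle $S(x,d(x,o)+s)$ with $x\in U$ contains $E$. The centers of these circles fill an open set, and their radii contain an interval. Since $E$ is a null set of dimension $1$, all the assertions follow.

In case (i), let $o$ be the cone point. Take $U$ and $V$ in two thin sectors at $o$ that are separated by an angle greater than $\pi$ on both sides.

In case (ii) we use branching geodesics, as in Hartman's examples \cite{Hartman}. The function $w(u)=1+|u|^{1+a}$ is convex. So the surface is CAT$(0)$, and local geodesics are shortest paths. Put $b(u)=\int_0^{|u|}(1-w^{-2})^{1/2}$. The functions $v\pm b(u)$ are $C^1$ and have unit gradient, so their gradient curves are shortest paths. The axis $u=0$ is a gradient curve of both.

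Along a gradient curve of $v-b(u)$, the quantity $|u|$ decreases at a rate comparable to $|u|^{(1+a)/2}$. So the curve merges with the axis in finite time. In the same way, gradient curves of $v+b(u)$ can leave the axis at any point. Let $o$ be the origin. Take $U$ among the curves that merge shortly before $o$, and $V$ among those that leave shortly after $o$. Each path from $U$ to $V$ formed in this way is a local geodesic through $o$. This gives \eqref{branch}.
\end{proof}

\begin{remark}
Zahl \cite{Zahl1} conjectured that, for a metric close to the Euclidean one, two distinct curves of the form $\{d_x\pm d_z=\text{const}\}$ meet $O(1)$ times. His aim was to deduce Wolff's estimate for such metrics. We do not settle that conjecture. Lemma \ref{three} bounds the regular intersections of two hyperbolas with a common focus, and it needs no closeness assumption.
\end{remark}

\begin{remark}
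We have not tried to optimize the power of the logarithm in Theorem \ref{thmW}. We also leave open whether another theorem of Wolff \cite{Wolff00} extends to this setting: if a set of centers has dimension greater than $1$, must every union of circles of positive length about these centers have positive area?
\end{remark}

\end{document}
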